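\documentclass[aps,prl,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\str}{\operatorname{str}}
\newcommand{\sdet}{\operatorname{sdet}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\title{Localized and Delocalized Phases in the Field Theory\\
of the Random Flux Model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The ${\rm GL}(1|1)$ non-linear $\sigma$-model that describes the band center
of the random flux model is placed on a lattice and mapped exactly onto the
ground state problem of a classical random interface. On any graph and at any
coupling, all moments of the local density of states are shown to lie between
the magnetization of an XY model and a sum over self-avoiding walks. This
proves, with vortices included, that the theory has both a localized and a
delocalized phase in every dimension $d\ge2$, and that its chiral symmetry is
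spontaneously broken at large stiffness for $d\ge3$. For $d=2$ the density of
states is proved to diverge at the band center when the stiffness and the Gade
coupling are both large.
\end{abstract}

\maketitle

Whether a disordered conductor localizes is usually decided by deriving a
non-linear $\sigma$-model and then renormalizing it perturbatively. For systems
with a sublattice symmetry the second step is inconclusive. The standard example
is the random flux (RF) model,
$\hat H=-\sum_{\langle ij\rangle}c_i^\dagger U_{ij}c_j$, in which $N$-component
fermions hop on a $d$-dimensional hypercubic lattice with Haar distributed
amplitudes $U_{ij}\in{\rm U}(N)$. Altland and Simons~\cite{AS} found that its
$n$-point Green functions near the band center follow from the action
\begin{equation}
\label{Seff}
S[T]=-\int\Big[c_1\str(\partial T^{-1}\partial T)
+ic_2\str\big(\hat\epsilon\,(T+T^{-1})\big)
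+c_3\big(\str T^{-1}\partial T\big)^2\Big],\qquad T\in{\rm GL}(n|n),
\end{equation}
together with a boundary term. In lattice units $c_1=N/8d$, and the Gade
coupling $c_3$ is of order one. From the one-loop renormalization of $c_1$ they
inferred that the $2d$ band center is metallic for $N\gg1$.

The action (\ref{Seff}) is common to all systems of symmetry class
AIII~\cite{Zirnbauer}, and much has been learned about it. In two dimensions
$c_1$ is unrenormalized to all orders~\cite{Gade,GLL}, and the density of states
(DoS) is predicted to diverge at $\epsilon=0$~\cite{Gade,MDH,MRF}. Yet
simulations of chiral lattice models also find localized phases~\cite{MDH,BC,KGM}.
K\"onig {\it et al.}~\cite{Koenig} traced these to vortices of the field $T$,
which perturbation theory misses, and obtained a transition from an expansion in
the vortex fugacity. A mean field theory of vortex loops has been given for
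$d=3$~\cite{ZS}. Proofs of a phase transition exist for the hyperbolic model
$H^{2|2}$ in $d\ge3$~\cite{DSZ,DS}, but that model has no compact sector and no
vortices. We know of no earlier proof that (\ref{Seff}) has a delocalized phase.

This Letter has two aims. The first is to reduce the $n=1$ theory, which governs
the DoS, to a problem of classical probability without any approximation. The
second is to use that reduction to establish both phases. We take the field
theory as our starting point: its derivation from $\hat H$, which is controlled
by $1/N$, is not made rigorous here.

To give (\ref{Seff}) a non-perturbative meaning, consider a finite connected
graph (multiple links are allowed) with a root $o$ and a set $V$ of other sites.
Each link $\ell=\langle xy\rangle$ carries a coupling $J_\ell>0$ and an
independent centered Gaussian variable $a_{xy}=-a_{yx}$ of variance
$\sigma_\ell^2\ge0$. Each link gives two directed edges $e=(x\to y)$. We set
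\begin{equation}
\label{Slat}
S[T]=\sum_{e=(x\to y)}w_e\str(T_x^{-1}T_y),\qquad
w_e=\tfrac12J_\ell\,\ee^{a_{xy}},\qquad T_o=1,
\end{equation}
where $\str T=T_{\rm BB}-T_{\rm FF}$. The integration domain is the standard
one~\cite{Zirnbauer}: the positive half-line in the boson-boson (BB) block and
the whole unit circle in the fermion-fermion (FF) block. All vortex
configurations are therefore included. Brackets $\langle\cdots\rangle$ denote
the integral over $T$ with weight $\ee^{-S}$, followed by the average over $a$.

On the hypercubic lattice we take $J_\ell=J$ and $\sigma_\ell=\sigma$. The
action of a link is $X\cosh a+Y\sinh a$, where
$X\simeq-\frac J2\str(\partial T^{-1}\partial T)$ and
$Y\simeq J\str(T^{-1}\partial T)$. Averaging over $a$ and keeping two gradients
reproduces (\ref{Seff}) with
\begin{equation}
\label{match}
c_1=\tfrac12J\,\ee^{\sigma^2/2},\qquad c_3=2c_1^2\sinh\sigma^2 ,
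\end{equation}
so that all values $c_1>0$, $c_3\ge0$ are covered. (The equivalence of the Gade
term to a random imaginary vector potential is familiar from Ref.~\cite{GLL}.)
We use two geometries. The {\it closed} system is a torus of side $L$ in which
every site is also linked to $o$, with $J_\ell=h$ and $\sigma_\ell=0$. These
links represent an imaginary energy $\epsilon=ih/2c_2$. The {\it open} system is
the cube $[-L,L]^d$ with all exterior sites identified with $o$. It describes a
sample at $\epsilon=0$ with an absorbing surface.

Our observable is
\begin{equation}
\nu_x=(T_x)_{\rm BB}\equiv\ee^{u_x}.
\end{equation}
In the supersymmetry method it represents the local DoS in units of its saddle
point value. In the open system it measures the intensity that reaches the
surface from $x$, and exponential decay of its fractional moments with $L$ is
the usual signature of localization~\cite{AM}.

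The first result identifies the distribution of $u$. Write $\nabla_eu=u_y-u_x$
for $e=(x\to y)$, with $u_o=0$. Given $a$, let $\Pi_e$ be independent Poisson
point processes on $\mathbb R$ with intensities $w_e\ee^\tau d\tau$. For integer
sources $b\in\mathbb Z^V$ define the random energy
\begin{equation}
\label{E}
E_b(u)=\sum_e\sum_{\tau\in\Pi_e}\max(\nabla_eu-\tau,0)-\sum_{x\in V}b_xu_x .
\end{equation}

\smallskip
{\bf Theorem 1.} {\it Almost surely $E_b$ has a pointwise least minimizer. At
fixed $a$, its probability density equals the function $\rho_b(u)$ obtained by
integrating $\ee^{-S}\prod_x(\sdet T_x)^{b_x}$ over all variables other than $u$.}
\smallskip

Thus $\nu_x$ is a genuine random variable. The second result bounds it on both
sides, in the source-free theory $b=0$. Let $m_x$ be the expectation of
$\cos\theta_x$ in the classical XY model on the same graph, with weight
$\exp\sum_\ell J_\ell\cos(\theta_y-\theta_{y'})$ for $\ell=\langle yy'\rangle$
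and with $\theta_o=0$. In terms of modified Bessel functions, let
\begin{equation}
\label{lambda}
\lambda_s(J)=J\big[I_0(J)K_{s-1}(J)+I_1(J)K_s(J)\big].
\end{equation}

\smallskip
{\bf Theorem 2.} {\it On every graph, for all $J_\ell$ and $\sigma_\ell$, and
for every $s>0$,
\begin{equation}
\label{main}
m_x\;\le\;\langle\nu_x^s\rangle\;\le\;
\sum_{\gamma:\,o\to x}\ \prod_{\ell\in\gamma}
\lambda_s(J_\ell)\,\ee^{s^2\sigma_\ell^2/2},
\end{equation}
where $\gamma$ runs over self-avoiding paths. Moreover,}
\begin{equation}
\label{typ}
\tfrac12\Big(1-\sqrt{1-m_x^2}\Big)\;\le\;\Prob(\nu_x\ge1)\;\le\;\tfrac12 .
\end{equation}
\smallskip

To turn these bounds into a phase diagram we use three known facts about the XY
model.
\begin{itemize}
\item[(G)] The expectation of any product of functions $\cos(q\cdot\theta)$,
with integer vectors $q$, is non-negative and non-decreasing in every
coupling~\cite{Ginibre}.
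\item[(KT)] Let $C(x)$ be the expectation of $\cos(\theta_0-\theta_x)$ on
$\mathbb Z^2$, in the infinite volume limit with free boundaries. For all $J$ at
or above the finite Kosterlitz-Thouless coupling $J_{\rm KT}$,
$C(x)\ge c(1+|x|)^{-\eta}$ with $\eta=\eta(J)\le1$~\cite{vEL}. One may take
$\eta(J)\to0$ as $J\to\infty$~\cite{FS}.
\item[(LRO)] For $d\ge3$ the spontaneous magnetization satisfies
$m_*^2\ge1-2G_d/J$, where
$G_d=\int\frac{d^dk}{(2\pi)^d}[2\sum_\mu(1-\cos k_\mu)]^{-1}$ and
$G_3\approx0.253$~\cite{FSS}.
\end{itemize}
Here and below, $c$ and $c'$ are positive constants that do not depend on
position, $L$ or $h$. Lower bounds for the closed system refer to
$\liminf_{L\to\infty}$ at fixed small $h$.

\smallskip
{\bf Theorem 3.} {\it
\begin{itemize}
\item[(a)] Let $\mu=(2d-1)\ee^{\sigma^2/2}\lambda_1(J)<1$, as is the case for
small $J$. Then $\langle\nu_0\rangle\le2\mu^{L+1}/(1-\mu)$ in the open system,
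and $\langle\nu_0\rangle\le2\lambda_1(h)/(1-\mu)=O(h\ln h^{-1})$ in the closed
system.
\item[(b)] Let $d=2$ and $J\ge J_{\rm KT}$. For all $\sigma\ge0$ and $s>0$,
$\langle\nu_0^s\rangle\ge cL^{-\eta}$ in the open system, and
$\langle\nu_0^s\rangle\ge ch^{\eta/2}$ in the closed system.
\item[(c)] Let $d=2$ and $\sigma>0$, and let $J$ be so large that
$\kappa=\min(\sigma^2,1)/256\pi-2\eta$ is positive. Then
$\langle\nu_0\rangle\ge ch^{-\kappa}$ in the closed system.
\item[(d)] Let $d\ge3$ and $J>2G_d$. For all $\sigma\ge0$ and $s>0$,
\[
\langle\nu_0^s\rangle\ge\sqrt{1-2G_d/J},\qquad
\Prob(\nu_0\ge1)\ge\tfrac12\big(1-\sqrt{2G_d/J}\,\big).
\]
These bounds hold for all $L$ in the open system and for all $h>0$ in the closed
system.
\end{itemize}}
\smallskip

The proofs occupy the last part of the Letter. We first discuss what the results
mean for the various problems that share the action (\ref{Seff}).

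{\it Chiral Random Matrix Theory:} When the graph is a tree, the upper bound in
(\ref{main}) is an equality. A single site linked to the root therefore has
$\langle\nu\rangle=\lambda_1(h)$, which is the known resolvent of the chiral
unitary ensemble~\cite{Verbaarschot}. This zero-dimensional function reappears
in (\ref{main}) as the weight per step of a walk, and so yields an explicit
criterion for localization in any dimension. For $d=2$ and $\sigma=0$, the value
$J=0.1$ is already localized. Wherever the criterion holds, the DoS vanishes at
the band center at least as fast as that of a random matrix. The analogous
localization theorem for $H^{2|2}$ is due to Disertori and Spencer~\cite{DS},
who also expand in self-avoiding walks.

{\it Two-Dimensional Sublattice Models:} Parts (a) and (b) of Theorem~3 prove
that there is a localization transition, as predicted in Ref.~\cite{Koenig}.
They also constrain its position: vortices cannot localize the $\sigma$-model
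unless they disorder the XY model with the same $J$. The constants of
Ref.~\cite{AS} give $J\simeq N/4d$ and $\sigma=O(1/N)$. Part (b) thus applies
for all sufficiently large $N$, and the absence of localization inferred there
at one loop is an exact property of the field theory. No topological term is
needed to protect it.

Part (c) proves that the DoS diverges in a region of the delocalized phase. Here
we fall short of the predictions in two respects. The expected singularity is
$h^{-1}$ up to subleading factors~\cite{Gade,MDH,MRF}, whereas our exponent
$\kappa$ is small. Also, (c) holds at fixed $c_3/c_1^2$ and large $c_1$, which
does not cover the RF-value $c_3=O(1)$. For that value we have only the bound (b).

{\it Lattice QCD:} In the language of gauge theory, (\ref{Seff}) is the quenched
chiral Lagrangian, $h$ is the valence quark mass, and $\langle\nu\rangle$ is the
condensate. Part (d) shows that the condensate survives the limit $h\to0$, while
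by (a) it vanishes for small $J$. The second bound in (d) shows that this is not
an effect of rare events. At large $J$, the center of an arbitrarily large open
sample has $\nu_0\ge1$ with probability close to one half. The proof of chiral
long-range order by Salmhofer and Seiler~\cite{SS} concerns dynamical quarks,
for which the non-compact sector is absent.

{\it Classical Random Media:} The energy (\ref{E}) describes an elastic
interface at zero temperature, with a random convex potential on each link.
Motrunich, Damle and Huse~\cite{MDH} related chiral hopping models to the ground
states of random dimer models in a limit of strong disorder. Theorem~1 shows
that in the field theory a relation of this kind is exact at every coupling. It
plays the role for class AIII that the vertex-reinforced jump process plays for
$H^{2|2}$~\cite{ST}.

We now turn to the proofs. The triangular coordinates and the spanning trees of
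steps (i) and (ii) are adapted from the treatment of $H^{2|2}$ in
Ref.~\cite{DSZ}. The new difficulty is the compact field, which makes the weight
complex. It is overcome by observing that all Fourier coefficients of that
weight are non-negative.

\smallskip
(i) {\it Coordinates.} We write
\begin{equation}
T=\begin{pmatrix}1&0\\ \chi&1\end{pmatrix}
\begin{pmatrix}\ee^{u}&0\\0&\ee^{i\theta}\end{pmatrix}
\begin{pmatrix}1&\xi\\0&1\end{pmatrix}
=\begin{pmatrix}\ee^u&\ee^u\xi\\ \ee^u\chi&\ee^{i\theta}+\ee^u\chi\xi\end{pmatrix},
\end{equation}
with $u\in\mathbb R$, $\theta\in[0,2\pi)$ and Grassmann variables $\chi,\xi$.
Then $\sdet T=\ee^{u-i\theta}$. The invariant measure of ${\rm GL}(1|1)$ is flat
in the matrix elements. In these coordinates it becomes
$\ee^{-u+i\theta}\,du\,\frac{d\theta}{2\pi}\,d\xi\,d\chi$, where we normalize
the Grassmann integral by $\int\ee^{\chi^TM\xi}=\det M$. The weight decays
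doubly exponentially in $u$, so the change of variables produces no boundary
terms. Cyclicity of the supertrace gives, for $e=(x\to y)$,
\begin{equation}
\str(T_x^{-1}T_y)=\ee^{\nabla_eu}-\ee^{i\nabla_e\theta}
-\ee^{u_y-i\theta_x}\,\nabla_e\chi\,\nabla_e\xi .
\end{equation}

\smallskip
(ii) {\it Positivity.} The Grassmann integral is the determinant of a weighted
Laplacian. By the matrix-tree theorem it equals
$\sum_F\prod_{e\in F}w_e\ee^{u_y-i\theta_x}$, where $F$ runs over spanning trees
with a direction chosen for each link. Split $F$ into the set $F_{\rm in}$ of
edges pointing towards the root and the set $F_{\rm out}$ of edges pointing away
from it. Assign the measure factor $\ee^{-u_v+i\theta_v}$ of each site $v$ to
the first edge on the tree path from $v$ to $o$. For $e\in F_{\rm in}$ we have
$v=x$, and the two factors combine to $w_e\ee^{\nabla_eu}$. For
$e\in F_{\rm out}$ we have $v=y$, and they combine to $w_e\ee^{i\nabla_e\theta}$.

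For a function $n$ on directed edges, define its net inflow $\partial n$ by
$\sum_en_e\nabla_eu=\sum_{x\in V}(\partial n)_xu_x$. For $q\in\mathbb Z^V$ let
\begin{equation}
\label{Z}
Z_a(q)=\int\prod_{x\in V}\frac{d\theta_x}{2\pi}\;\ee^{-iq\cdot\theta}
\exp\Big(\sum_ew_e\ee^{i\nabla_e\theta}\Big)
=\sum_{n:\,\partial n=q}\ \prod_e\frac{w_e^{n_e}}{n_e!},
\end{equation}
where the $n_e$ are non-negative integers. Integration over $\theta$ now gives
\begin{equation}
\label{rho1}
\rho_b(u)=\ee^{b\cdot u}\sum_FW_F(u)\,Z_a(b-\partial1_{F_{\rm out}}),\qquad
W_F(u)=\ee^{-\sum_ez_e}\prod_{e\in F_{\rm in}}z_e\prod_{e\in F_{\rm out}}w_e ,
\end{equation}
with $z_e=w_e\ee^{\nabla_eu}$. Every term is positive. Insert the series
(\ref{Z}). The constraint on $n$ implies
$b\cdot u=\sum_e(n+1_{F_{\rm out}})_e\nabla_eu$, and hence
\begin{equation}
\label{rho2}
\rho_b(u)=\sum_F\ \sum_{n:\ \partial(n+1_{F_{\rm out}})=b}\
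\prod_{e\in F}z_e\ \prod_e\ee^{-z_e}\frac{z_e^{n_e}}{n_e!}.
\end{equation}

\smallskip
(iii) {\it Proof of Theorem 1.} Let $n_e(u)$ be the number of points of $\Pi_e$
strictly below $\nabla_eu$. It is a Poisson variable of mean $z_e$, and $z_e$ is
also the intensity of $\Pi_e$ at $\nabla_eu$. Choose a tree $F$ and a point
$\tau_e\in\Pi_e$ for each $e\in F$. The equations $\nabla_eu=\tau_e$ determine
$u$, with unit Jacobian. Call the choice {\it admissible} if
$\partial(n(u)+1_{F_{\rm out}})=b$. The Mecke formula~\cite{LP} evaluates the
mean of a sum over Poisson points by integrating their positions against the
intensity, leaving the law of the other points unchanged. Comparison with
(\ref{rho2}) shows that, for any $f\ge0$, the integral $\int f\rho_b\,du$ is the
mean of the sum of $f(u)$ over all admissible choices. It remains to show that
there is exactly one admissible choice and that it gives the least minimizer.

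We remove the degeneracy of the minimum by a perturbation familiar from network
flow problems~\cite{Cunningham}. Let $E^\zeta=E_b+\zeta\sum_xu_x$ with
$0<\zeta<1/|V|$. Each $\Pi_e$ is infinite, but has finitely many points below
any level. Hence $E^\zeta$ is convex, piecewise linear, and tends to infinity
with $|u|$. Call $e$ {\it tight} at $u$ if $\nabla_eu\in\Pi_e$. Almost surely
there is no $u$ at which the tight edges contain a cycle, or both directions of
one link, because that would require a signed sum of points of independent
processes to vanish. By convexity, $u$ minimizes $E^\zeta$ if and only if there
are slopes $j_e$ with
\begin{equation}
\label{opt}
(\partial j)_x=b_x-\zeta,\qquad j_e\in[n_e,n_e+1]\ \text{ if $e$ is tight},
\qquad j_e=n_e\ \text{ otherwise}.
\end{equation}

Let $u$ be an extreme point of the compact convex set of minimizers. Its tight
edges connect every site to $o$. Otherwise $E^\zeta$ would be affine, and hence
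constant, under small shifts of either sign of a component not containing $o$,
and $u$ would not be extreme. The tight edges therefore form a spanning tree
$F$. For $e\in F$ let $V_e$ be the set of sites that $e$ separates from $o$ in
$F$. Sum the first condition in (\ref{opt}) over $V_e$. All edges other than $e$
contribute integers, and $0<\zeta|V_e|<1$. Therefore
\begin{equation}
\label{j}
j_e=n_e+1-\zeta|V_e|\quad(e\in F_{\rm out}),\qquad
j_e=n_e+\zeta|V_e|\quad(e\in F_{\rm in}).
\end{equation}
The terms proportional to $\zeta$ have net inflow $-\zeta$ at every site. The
first condition in (\ref{opt}) thus reduces to admissibility, and an admissible
choice exists.

Conversely, for any admissible choice the slopes (\ref{j}) satisfy (\ref{opt})
for every $\zeta\in(0,1/|V|)$. They lie strictly inside their intervals on all
edges of a spanning tree, so $u$ is the only minimizer of $E^\zeta$. Since $F$
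is the set of tight edges of $u$, the admissible choice is unique. Letting
$\zeta\to0$, we see that $u$ minimizes $E_b$ and has the smallest value of
$\sum_xu_x$ among its minimizers. Finally, a sum of convex functions of
differences satisfies
$E_b(\min(u,v))+E_b(\max(u,v))\le E_b(u)+E_b(v)$. If $v$ is any minimizer, then
so is $\min(u,v)$, which forces $u\le v$. This proves Theorem~1. In particular
$\int\rho_b\,du=1$ for all $b$.

\smallskip
(iv) {\it A correlation inequality.} We claim that for all $a$ and $q$
\begin{equation}
\label{ineq}
Z_a(q+\delta_x)\,Z_a(q-\delta_x)\ \ge\ m_x^2\,Z_a(q)^2 ,
\end{equation}
where $\delta_x$ is the unit vector at $x$. Regev and
Stephens-Davidowitz~\cite{RSD} proved an inequality of this form for Gaussian
sums over lattices. We combine their use of the Cauchy-Schwarz inequality with
Ginibre's doubling of variables~\cite{Ginibre}.

Fix an orientation of each link. Then
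$Z_a(q)=\sum_{\partial k=q}\prod_\ell I_{k_\ell}(J_\ell)\ee^{a_\ell k_\ell}$
with $k_\ell\in\mathbb Z$. The Fourier coefficients of the identity
$\ee^{J\cos(\alpha+\beta)}\ee^{J\cos(\alpha-\beta)}=\ee^{2J\cos\alpha\cos\beta}$
give
\begin{equation}
I_k(J)I_{k'}(J)=\sum_{p\ge0}\frac{(2J)^p}{p!}A_p(k+k')A_p(k-k'),\qquad
A_p(g)=\int_0^{2\pi}\frac{d\alpha}{2\pi}\,\ee^{-ig\alpha}\cos^p\alpha\ \ge0 .
\end{equation}
Since $A_p(g)=0$ unless $g\equiv p\pmod2$, the variables $g=k+k'$ and $g'=k-k'$
may be summed independently. Using $\ee^{ak}=\ee^{ag/2}\ee^{ag'/2}$ we obtain
\begin{equation}
\label{gram}
Z_a(q)Z_0(q')=\sum_p\Phi_p(q+q')\,\Phi_p(q-q')
\prod_\ell\frac{(2J_\ell)^{p_\ell}}{p_\ell!},\qquad
\Phi_p(r)=\sum_{\partial g=r}\prod_\ell A_{p_\ell}(g_\ell)\,\ee^{a_\ell g_\ell/2}.
\end{equation}
The sum over $p$ is a scalar product of the real vectors $\Phi(q+q')$ and
$\Phi(q-q')$. The case $q'=0$ shows that $\Phi(r)$ has squared norm
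$Z_a(r)Z_0(0)$. Hence
$Z_a(q)^2Z_0(q')^2\le Z_a(q+q')Z_a(q-q')Z_0(0)^2$. For $q'=\delta_x$ this is
(\ref{ineq}), because $m_x=Z_0(\delta_x)/Z_0(0)$.

\smallskip
(v) {\it Lower bounds in Theorem 2.} Let $u$ and $u^\pm$ be the least minimizers
of $E_0$ and $E_{\pm\delta_x}$. Let $f(t)$ and $f_\pm(t)$ be the probability
densities of their values at $x$, averaged over $a$. In the product $f_+f_-$ the
prefactors $\ee^{\pm t}$ of (\ref{rho1}) cancel. Apply the Cauchy-Schwarz
inequality to the sum over $F$ and to the integrals over $a$ and the remaining
$u_y$. With (\ref{ineq}) this gives
\begin{equation}
\label{key}
\sqrt{f_+(t)f_-(t)}\ \ge\ m_xf(t).
\end{equation}

Exchanging the point processes on the two directions of every link, and changing
the sign of $a$, preserves the law of the disorder and turns $E_0(u)$ into
$E_0(-u)$. Hence $E_0$ has a greatest minimizer $\bar u$, distributed like $-u$.
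Next, if $v$ minimizes $E_b$ and $v'$ minimizes $E_{b+\delta_x}$, adding the two
minimality conditions gives $v'_x\ge v_x$. Therefore
\begin{equation}
\label{order}
u^-_x\le u_x\le\bar u_x\le u^+_x .
\end{equation}
Integrating (\ref{key}) and using the Cauchy-Schwarz inequality once more, we find
\begin{equation}
m_x^2\le\langle\ee^{-su_x^+}\rangle\langle\ee^{su_x^-}\rangle
\le\langle\ee^{-s\bar u_x}\rangle\langle\ee^{su_x}\rangle
=\langle\nu_x^s\rangle^2 ,
\end{equation}
which is the lower bound in (\ref{main}).

Now let $P=\Prob(u_x\ge0)$. By (\ref{order}), $P\le\Prob(\bar u_x\ge0)=1-P$, so
$P=\sin^2\omega$ with $0\le\omega\le\pi/4$. Also by (\ref{order}),
$\Prob(u_x^+\le0)=\sin^2\alpha$ and $\Prob(u_x^->0)=\sin^2\beta$ with
$0\le\alpha,\beta\le\omega$. Integrating (\ref{key}) separately over $t\le0$ and
$t>0$ gives
\[
m_x\le\sin\alpha\cos\beta+\cos\alpha\sin\beta\le\sin2\omega=2\sqrt{P(1-P)} .
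\]
This proves (\ref{typ}). Integration over $t\le-K$ gives a tail estimate that
will be needed in step (viii):
\begin{equation}
\label{tail}
m_x\Prob(u_x\le-K)\le\Prob(u_x^+\le-K)^{1/2}\le\Prob(u_x\ge K)^{1/2}.
\end{equation}

\smallskip
(vi) {\it Upper bound in Theorem 2.} The energy of a link traversed from $x$ to
$y$ is a convex function of $u_y-u_x$. Let $r_{xy}$ be its least minimizer, so
that the function is non-decreasing on $[r_{xy},\infty)$. By Theorem~1 and
(\ref{rho1}), applied to a single link, $r_{xy}+a_{xy}$ is independent of
$a_{xy}$ and has density
\[
\tfrac12J_\ell\big[I_0(J_\ell)\,\ee^{-t}+I_1(J_\ell)\big]\ee^{-J_\ell\cosh t}.
\]
Hence $\langle\ee^{sr_{xy}}\rangle=\lambda_s(J_\ell)\ee^{s^2\sigma_\ell^2/2}$.

For the least minimizer $u$ of $E_0$, let $R$ be the set of sites that can be
reached from $o$ by steps $x\to y$ with $u_y-u_x\le r_{xy}$. Every link leaving
$R$ has $u_y-u_x>r_{xy}$. If some site lay outside $R$, lowering $u$ slightly on
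the complement of $R$ would not raise the energy, and $u$ would not be least.
Every site $x$ is therefore the end of a self-avoiding path $\gamma$ from $o$
with $u_x\le\sum_\gamma r$. This implies
$\ee^{su_x}\le\sum_\gamma\prod_{\ell\in\gamma}\ee^{sr}$. The variables $r$ on
different links are independent, and averaging completes the proof of Theorem~2.
On a tree the links can be minimized separately, which gives equality.

\smallskip
(vii) {\it Parts (a), (b) and (d) of Theorem 3.} There are at most $2(2d-1)^k$
self-avoiding lattice walks of $k$ steps from the origin. In the open system a
path to $o$ has at least $L+1$ steps. In the closed system it consists of a
lattice walk and one link to $o$. Summing the geometric series in (\ref{main})
gives (a), since $\lambda_1(J)\simeq J\ln J^{-1}$ for small $J$.

For (b) and (d) it suffices to bound $m_0$. Sending all XY couplings outside the
cube to infinity turns $C(x)$, for an exterior site $x$, into the magnetization
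$m_0$ of the open system. By (G) and (KT), $m_0\ge cL^{-\eta}$ in $d=2$.

In the closed system we switch off the field $h$ outside a square $D$ centered
at the origin, with $c/h\le|D|\le1/h$. By (G) this lowers $m_0$. Let
$M=\sum_{y\in D}\cos\theta_y$ and denote zero-field XY averages by
$[\,\cdots]$. Then
\begin{equation}
\label{mh}
m_0\ge\frac{[\cos\theta_0\,\ee^{hM}]}{[\ee^{hM}]}
\ge\frac h{\ee}\,[M\cos\theta_0]
=\frac h{2\ee}\sum_{y\in D}[\cos(\theta_0-\theta_y)] .
\end{equation}
We used $hM\le1$ in the denominator. In the numerator we kept one term of a
power series whose terms are non-negative by (G). As $L\to\infty$, (G) bounds
the last summand from below by $C(y)$. Hence $m_0\ge ch^{\eta/2}$, which proves (b).

For $d\ge3$ the infinite volume magnetization is non-decreasing in $h$, so it is
at least $m_*$. By (G) it is smaller than the magnetization of the open cube in
the same field. Letting $h\to0$ gives $m_0\ge m_*$ for the open system as well.
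Now (LRO) and Theorem~2 prove (d).

\smallskip
(viii) {\it Part (c) of Theorem 3.} The idea is to lift the interface near the
origin by a gauge transformation of $a$. Put $\Lambda=\ln h^{-1}$ and
$\bar\sigma=\min(\sigma,1)$. Take $L$ so large that
$m\equiv m_0\ge ch^{\eta/2}$. By translation invariance, $m_x$ and the law of
$u_x$ do not depend on $x$. Since $\kappa<1/4$, we may assume
$\langle\nu_0\rangle\le h^{-1/4}$. Markov's inequality and (\ref{tail}) then give
\[
\Prob(u_x\ge\Lambda/2)\le h^{1/4},\qquad
\Prob(u_x\le-\Lambda/2)\le h^{1/8}/m .
\]

Let $B$ be a square of side $h^{-1/32}+O(1)$ centered at the origin. Let
$\mathcal A$ be the event that $u_0\ge0$, that $|u_x|<\Lambda/2$ throughout $B$,
and that all Poisson points on links between $B$ and $o$ exceed $3\Lambda/4$.
The mean number of points violating the last condition is $|B|h^{1/4}$.
Eq.~(\ref{typ}) implies $\Prob(u_0\ge0)\ge m^2/4$. Thus, for small $h$,
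\begin{equation}
\Prob(\mathcal A)\ge m^2/4-c'h^{1/16}/m\ge m^2/8 ,
\end{equation}
where we used that $\kappa>0$ implies $3\eta/2<1/16$.

Let $G_B$ be the Green function of the lattice Laplacian in $B$ with Dirichlet
conditions, so that $G_B(0,0)=\Lambda/64\pi+O(1)$. The function
$\varphi_x=\bar\sigma^2G_B(0,x)/2$ vanishes outside $B$ and satisfies
\[
0\le\varphi_x\le\varphi_0\le\Lambda/4,\qquad
\sum_\ell(\nabla_\ell\varphi)^2=\bar\sigma^2\varphi_0/2 ,
\]
the sum running over nearest neighbor links. Shift the Poisson points of each
nearest neighbor edge by $\nabla_e\varphi$, and leave the links to $o$
unchanged. This produces the energy $E'$ of a model in which $a_e$ has mean
$-\nabla_e\varphi$.

On $\mathcal A$ we have $E'(v+\varphi)=E_0(v)$ for all $v$ near $u$, because the
links between $B$ and $o$ contribute to neither side. For a convex function,
being the least minimizer is a local property. Hence $u+\varphi$ is the least
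minimizer of $E'$, and in the shifted model the event $u_0\ge\varphi_0$ has
probability at least $m^2/8$.

The density of the shifted Gaussian law relative to the original one has mean
square $\exp[\sum_\ell(\nabla_\ell\varphi)^2/\sigma^2]\le\ee^{\varphi_0/2}$. By
the Cauchy-Schwarz inequality, the original model therefore has
$\Prob(u_0\ge\varphi_0)\ge\ee^{-\varphi_0/2}m^4/64$. It follows that
\begin{equation}
\langle\nu_0\rangle\ge\ee^{\varphi_0/2}\,m^4/64
\ge c\,h^{-\bar\sigma^2/256\pi+2\eta}=c\,h^{-\kappa},
\end{equation}
which completes the proof.

\smallskip
In summary, the lattice ${\rm GL}(1|1)$ theory of the RF-model is equivalent to
a classical ground state problem, and it is always at least as ordered as the XY
model with the same couplings. As a result it has a delocalized phase at large
stiffness, as well as a localized phase at small stiffness, in every dimension
$d\ge2$. Our bounds concern the local DoS. They do not determine the
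conductance, and they do not show that the two phases meet at a single critical
coupling. These questions remain open, as does the extension of the proof to the
microscopic Hamiltonian at finite $N$.

\end{document}
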